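# The étale site of modular representation theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all commutative separable algebras, finite-dimensional or not, in the stable module category of a finite group $G$. This settles Balmer's question whether the finite-dimensional ones come from $G$-sets: the answer is yes for all $p$-groups and no in general. The proof rests on a converse to the étale rigidity theorem of Hesselholt and Pstrągowski.

## 1. Introduction

Hesselholt and Pstrągowski call a map of $\mathbb E_\infty$-rings *étale* if it induces an étale map of graded-commutative (Dirac) homotopy rings. They prove *étale rigidity*: étale $R$-algebras are equivalent to étale $\pi_*R$-algebras [HP, Theorem 1.10].

There is also an intrinsic notion of étaleness. An algebra in a tensor category is *separable* if its multiplication has a bimodule section. **In this paper separable algebras are always commutative.** Étale algebras and their localizations are separable, and the basic problem is to find out what else is.

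The fundamental further examples come from group theory. Let $G$ be a finite group and $k$ a field of characteristic $p>0$. For each finite $G$-set $Z$, the permutation module $k^Z$ with its pointwise product is separable. For instance, if $H<G$ are $p$-groups, then $C^*(BG;k)\to C^*(BH;k)$ is separable but not étale.

> **Question** (Balmer [Bal, Question 4.7]). Let $k$ be separably closed. Is every separable algebra in $\operatorname{stmod}(kG)$ isomorphic to some $k^Z$?

### Previous results

* Balmer and Carlson [BC] answered yes for cyclic $p$-groups.
* Naumann and Pol [NP] classified the separable algebras of finite degree for groups of $p$-rank one. Gómez and Pol [GP] extended this to some infinite groups, such as $SL_2(\mathbb Z)$. Beyond rank one, the question is described as completely open in [NPR].
* Mathew [Ma2, §9] determined the finite covers of the stable module category of every finite group. By [NP], these are the dualizable separable algebras of finite, locally constant degree. This condition excludes most of the $k^Z$.
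* Neeman [Nee, Theorem 7.10] showed that all separable algebras in the derived category of a Noetherian scheme are localizations of étale algebras.
* Naumann and Pol showed that *dualizable* separable $R$-algebras are étale when $R$ is even periodic, $\pi_0R$ is regular Noetherian and $2$ is invertible. They also treat connective rings, Lubin–Tate theories and $K$-theory [NP, Theorem B].

### New results

Let $\mathcal A(G)$ be the category of $G$-sets $G/E$ with $E$ an elementary abelian $p$-subgroup. Let $\mathcal A^*(G)$ be the full subcategory where $E\ne1$. We write $\mathcal F(E)$ for the value of a presheaf at $G/E$.

**Theorem A.** *Let $k$ be separably closed. The category of separable algebras in $\operatorname{stmod}(kG)$ is anti-equivalent to the category of presheaves of finite sets $\mathcal F$ on $\mathcal A^*(G)$ such that*
$$\mathcal F(E)\xrightarrow{\ \cong\ }\mathcal F(H)^{E/H}\qquad\text{for all }1\neq H\le E .$$
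*The algebra $k^Z$ corresponds to $E\mapsto Z^E$. Moreover:*

1. *If $G$ has a normal Sylow $p$-subgroup, every separable algebra is of the form $k^Z$. If $G$ is a $p$-group, $Z\mapsto k^Z$ is an anti-equivalence from the category of finite $G$-sets without free orbits.*
2. *For every $G$, there are finitely many indecomposable separable algebras up to isomorphism.*
3. *For every $p$, there is a solvable group with a separable algebra not of the form $k^Z$. For $p=2$ there is one of order $108$.*

We also remove all finiteness conditions on the algebra. The answer is then expressed in Dirac geometry. Let $X$ be the Dirac spectrum of an even regular Noetherian Dirac ring. Let $\mathcal E(X)$ be the category of locally Dirac ringed spaces over $X$ of the form $(U,\mathcal O_Y|_U)$, where $Y\to X$ is separated, étale and of finite type, and $U\subset|Y|$ is closed under generization. The fixed locus of an automorphism of $U$, meaning its equalizer with the identity, is open and closed. An action is *free* if all nontrivial elements have empty fixed locus.

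For $E$ elementary abelian, let $X_E$ be the Dirac spectrum of the polynomial subalgebra of $H^*(E;k)$ generated by the Bocksteins of $H^1(E;\mathbb F_p)$. A map $G/H\to G/E$ induces a linear embedding $X_H\to X_E$.

A *fixed-point system* $\mathcal F$ consists of objects $\mathcal F(E)\in\mathcal E(X_E)$ for $G/E\in\mathcal A(G)$, and morphisms $\mathcal F(E)\times_{X_E}X_H\to\mathcal F(H)$ for all maps $G/H\to G/E$. These must be compatible with identities and composition, and satisfy
$$\mathcal F(E)\times_{X_E}X_H\xrightarrow{\ \cong\ }\mathcal F(H)^{E/H}\qquad\text{for all }H\le E.\tag{1}$$
Put $\mathcal K(G)=\operatorname{Ind}D^b(kG)\simeq K(\operatorname{Inj}kG)$.

**Theorem B.** *For every finite group $G$ and every field $k$ of characteristic $p$, the category of all separable algebras in $\mathcal K(G)$ is anti-equivalent to the category of fixed-point systems. The separable algebras in $\operatorname{StMod}(kG)$ correspond to the systems with $\mathcal F(1)=\varnothing$.*

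The geometric input is the following converse to étale rigidity.

**Theorem C.** *Let $R$ be an $\mathbb E_\infty$-ring such that $\pi_*R$ is even, Noetherian and regular. The functor $U\mapsto\mathcal O(U)$ of §2.2 is an anti-equivalence from $\mathcal E(\operatorname{Spec}\pi_*R)$ to the category of all separable $R$-algebras. The dualizable separable algebras are exactly the finite étale ones.*

### Method

To a separable algebra over $C^*(BE;k)$ we attach a locally constant inertia subgroup $H\le E$. We show that an algebra with inertia $H$ is already separable over $C^*(BH;k)$. It then descends to the cochains on the classifying space of a torus, where Theorem C applies.

Descent to a torus is Mathew's idea [Ma1, Ma2]. The use of residue fields follows [BR, Ma2, NP]. The statement of Theorem C is modelled on Neeman's theorem.

## 2. Preliminaries

### 2.1. Separable algebras

Write $\operatorname{Sep}(\mathcal C)$ for the separable algebras in a presentably symmetric monoidal stable $\infty$-category $\mathcal C$, and $\operatorname{Sep}(R)=\operatorname{Sep}(\operatorname{Mod}_R)$. A *projection* is a ring map that inverts an idempotent. Its target is a *factor*.

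**(S1)** A separable algebra $A$ in the homotopy category has a unique $\mathbb E_\infty$-refinement. For every $\mathbb E_\infty$-algebra $C$, the space $\operatorname{Map}(A,C)$ is the set of homotopy ring maps [Ram, Theorem B]. Thus $\operatorname{Sep}(\mathcal C)$ is an ordinary category. It commutes with limits in $\mathcal C$ [Ram, Corollary 3.24; NP, Proposition 6.3].

**(S2)** $A$ is separable if and only if $A\otimes A\to A$ is a projection. In that case $B\otimes B\to B\otimes_AB$ is a projection for every $A$-algebra $B$. So $B$ is separable over $A$ if and only if it is separable.

For $f,g:A\to C$, let $\varepsilon(f,g)\in\pi_0C$ be the image of the idempotent defining $A\otimes A\to A$. A ring map $h$ out of $C$ satisfies $hf=hg$ if and only if $h(\varepsilon(f,g))=1$.

**(S3)** Let $D\to A$ be a map of $\mathbb E_\infty$-rings such that $A$ is a perfect $D$-module and $A\otimes_DA\simeq A$. Then it is a projection. Indeed, its fibre $I$ satisfies $A\otimes_DI=0$, and the dual $A^\vee$ is an $A$-module. Hence $A^\vee\otimes_DI=0$, the boundary map $A\to\Sigma I$ vanishes, and $D\to A$ splits $D$-linearly.

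### 2.2. Dirac geometry

Elements, ideals, fields, local rings and completions of Dirac rings are meant in the graded sense. A Noetherian even Dirac ring is *regular* if the maximal ideals of its local rings are generated by regular sequences.

By [HP, Theorem 1.9 and §4.2], an étale algebra over an even Dirac ring is the same as an evenly graded algebra whose underlying ring map is étale. We use the following standard facts in their evenly graded form.

* Regular rings are finite products of normal domains.
* Étale algebras over regular rings are regular.
* The completion of a regular local ring is regular and faithfully flat over it.
* The integral closure of a normal Noetherian domain in a finite étale algebra over its fraction field is a finite reflexive module.

Let $X=\operatorname{Spec}R_*$ be regular, even and connected, with fraction field $F$. Zariski's main theorem [HP, Theorem 1.8] gives a *normal form* for $\mathcal E(X)$. An object is a pair $(L,U)$, where:

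* $L$ is a finite étale $F$-algebra, and $N$ denotes the integral closure of $R_*$ in $L$;
* $U$ is a subset of the étale locus of $\operatorname{Spec}N\to X$ that is closed under generization and contains all generic points.

A morphism $(L',U')\to(L,U)$ is an $F$-algebra map $L\to L'$ such that $\operatorname{Spec}N'\to\operatorname{Spec}N$ carries $U'$ into $U$. In particular, morphisms extend to open neighbourhoods. Note also that $U$ is the intersection of its open neighbourhoods.

Let $R'$ be an $\mathbb E_\infty$-ring with a map $R_*\to\pi_*R'$. For $V$ affine and étale over $X$, étale rigidity gives a functorial étale $R'$-algebra $\mathcal O_{R'}(V)$ with homotopy $\Gamma(V)\otimes_{R_*}\pi_*R'$. Extend it by Zariski descent to separated étale $V$ of finite type. This is a finite limit over the intersections of an affine cover. For $U\subset Y$ in $\mathcal E(X)$, put
$$\mathcal O_{R'}(U)=\operatorname*{colim}_{U\subset V\subset Y,\ V\text{ open}}\mathcal O_{R'}(V).$$

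By flatness in the affine case, this construction commutes with base change, and $\mathcal O_{R'}(V)\otimes_{R'}\mathcal O_{R'}(V)=\mathcal O_{R'}(V\times_XV)$. The diagonal of $V$ is open and closed, so $\mathcal O_{R'}(U)$ is separable. We omit the subscript when $\pi_*R'=R_*$.

## 3. Proof of Theorem C

We may assume that $R_*=\pi_*R$ is a domain. Let $F$ be its fraction field and $\eta$ the generic point of $X=\operatorname{Spec}R_*$. In this section, tensor products of spectra are over $R$.

For a prime $\mathfrak p$, choose regular parameters $x_1,\dots,x_d$ at $\mathfrak p$ and put $K(\mathfrak p)=R_{\mathfrak p}/(x_1,\dots,x_d)$. Its homotopy is the residue field $\kappa(\mathfrak p)$. Write
$$\hat M_{\mathfrak p}=\lim_n M\otimes R_{\mathfrak p}/(x_1^n,\dots,x_d^n).$$
This is the Bousfield localization of $M$ at $K(\mathfrak p)$, so it preserves $\mathbb E_\infty$-algebras.

**Lemma 3.1.** *If $M\ne0$, then $K(\mathfrak p)\otimes M\neq0$ for some $\mathfrak p$.*

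*Proof.* Among the finite sequences $a$ whose Koszul quotient $M/a$ is nonzero, choose one for which the ideal $\mathfrak p=(a)$ is maximal. Elements of $\mathfrak p$ act nilpotently on $M/a$, and all other elements act invertibly. So $\mathfrak p$ is prime and $K(\mathfrak p)\otimes M/a\ne0$. ∎

In residue characteristic $2$, the ring $K(\mathfrak p)$ need not be homotopy commutative. The next proof allows for this.

**Lemma 3.2.** *Let $A\in\operatorname{Sep}(R)$. Then $B_{\mathfrak p}:=\pi_*\hat A_{\mathfrak p}$ is even and finite étale over $\pi_*\hat R_{\mathfrak p}$. Its closed fibre is $\pi_*(K(\mathfrak p)\otimes A)$.*

*Proof.* Assume that $R=R_{\mathfrak p}$. Write $K=K(\mathfrak p)$, $\kappa=\pi_*K$ and $\Lambda=\pi_*(K\otimes A)$.

By [Str, §3], each $R/x_i$ has an associative unital product $\mu_i$. Its Bockstein $Q_i$ is a derivation of odd degree with $Q_i^2=0$. The opposite product is $\mu_i+v_i\mu_i(Q_i\otimes Q_i)$ for some $v_i\in R_*$.

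Give $K=\bigotimes_iR/x_i$ the tensor product multiplication. The $Q_i$ are then anticommuting derivations of $\Lambda$, and
$$(-1)^{|a||b|}\,ba=ab+\sum_{\varnothing\ne I\subset\{1,\dots,d\}}\pm\, v_I\,Q_I(a)\,Q_I(b).$$
Therefore the subring $\Lambda^Q=\bigcap_i\ker Q_i$ is central in the graded sense.

*Step 1: $\Lambda^Q$ is even and finite étale over $\kappa$.* The Künneth isomorphism makes $\pi_*(K\otimes-)$ a monoidal functor. So $\Lambda$ is separable as an associative $\kappa$-algebra, and it is free as a module.

Apply [DI, Chapter II, §§2–3] to the underlying ungraded rings. Then $\Lambda$ is finite over $\kappa$, its centre is finite étale over $\kappa$, and its two-sided ideals are extended from the centre. In particular, it has no nonzero nilpotent ideal.

If $\operatorname{char}\kappa\neq2$, an odd element of $\Lambda^Q$ generates a square-zero ideal, so it vanishes. If $\operatorname{char}\kappa=2$, then $\Lambda^Q$ lies in the centre. The map $z\mapsto|z|z$ is a $\kappa$-linear derivation of the centre, so it is zero, and the centre is even. In both cases $\Lambda^Q$ is an even graded subalgebra of a finite étale algebra over a field. Hence it is finite étale.

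*Step 2: $\Lambda=\Lambda^Q$.* Suppose not. Applying a suitable monomial in the $Q_i$ to an element outside $\Lambda^Q$ gives $b\notin\Lambda^Q$ with all $Q_ib\in\Lambda^Q$. By Step 1, $b$ is odd.

Let $i_1,i_2:\Lambda\to\Lambda'=\pi_*(K\otimes A\otimes A)$ be the two ring maps. Let $e\in(\Lambda')^Q$ be the image of the separability idempotent of $\Lambda^Q$. The element
$$\delta=e\,(i_1b-i_2b)$$
is odd, and $Q_j\delta=e\,(i_1Q_jb-i_2Q_jb)=0$ for all $j$. Step 1, applied to $A\otimes A$, gives $\delta=0$.

Under $\Lambda'\cong\Lambda\otimes_\kappa\Lambda\to\Lambda\otimes_{\Lambda^Q}\Lambda$, the element $\delta$ maps to $b\otimes1-1\otimes b$. These two terms lie in different summands of the decomposition by parities, so $b\otimes1=0$. But $\Lambda^Q$ is a product of fields, so the inclusion $\Lambda^Q\subset\Lambda$ is split as a map of modules. Thus $b=0$, a contradiction.

*Step 3: completion.* Since $K\otimes A$ is even, all the modules $A/(x_1^{n_1},\dots,x_d^{n_d})$ are even, and their transition maps are surjective on homotopy. So a basis of $\Lambda$ lifts to $B_{\mathfrak p}$.

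The resulting map from a finite free $\hat R_{\mathfrak p}$-module to $\hat A_{\mathfrak p}$ is a $K$-equivalence of complete modules, hence an equivalence. So $B_{\mathfrak p}$ is finite free with étale closed fibre $\Lambda$, and is therefore étale. ∎

Taking $\mathfrak p=\eta$ shows that $L=\pi_*A_\eta$ is finite étale over $F$.

**Lemma 3.3.** *For $A\in\operatorname{Sep}(R)$, the map $\pi_0A\to\pi_0A_\eta$ is bijective on idempotents.*

*Proof.* If $A\neq0$, then some $B_{\mathfrak p}$ is nonzero by Lemmas 3.1 and 3.2. The composite $R_*\to\pi_*A\to B_{\mathfrak p}$ is then injective, so $A_\eta\ne0$. Applying this to the factors of $A$ proves injectivity.

The functor of idempotents preserves limits and filtered colimits of $\mathbb E_\infty$-rings. So $V\mapsto\operatorname{Idem}(A\otimes\mathcal O(V))$ is a sheaf on $X$ with stalks $\operatorname{Idem}(A_{\mathfrak p})$. By injectivity, it is a subsheaf of the constant sheaf $\operatorname{Idem}(L)$.

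Given $e\in\operatorname{Idem}(L)$, let $V\ni\eta$ be the largest open set on which $e$ is defined. Suppose $V\ne X$, and let $\mathfrak p$ be a minimal prime of $X\setminus V$. After localizing at $\mathfrak p$, the set $V$ becomes the punctured spectrum. We then have the fracture square
$$A_{\mathfrak p}\simeq\big(A_{\mathfrak p}\otimes\mathcal O(V)\big)\times_{\hat A_{\mathfrak p}\otimes\mathcal O(V)}\hat A_{\mathfrak p}.$$

As $B_{\mathfrak p}$ is normal, the image of $e$ in $B_{\mathfrak p}\otimes_{R_*}F$ is an idempotent $\hat e$ of $B_{\mathfrak p}$. The algebra $\hat A_{\mathfrak p}\otimes\mathcal O(V)$ is separable over $\hat R_{\mathfrak p}$, and the images of $e$ and $\hat e$ in it agree generically. By injectivity over $\hat R_{\mathfrak p}$, they agree. So $e$ extends to $A_{\mathfrak p}$, hence to a neighbourhood of $\mathfrak p$. This is a contradiction. ∎

Let $N$ be the integral closure of $R_*$ in $L$. Since $B_{\mathfrak p}$ is normal, the map $L\to B_{\mathfrak p}\otimes_{R_*}F$ carries $N$ into $B_{\mathfrak p}$. Let $U_A\subset\operatorname{Spec}N$ be the set of contractions of maximal ideals of the rings $B_{\mathfrak p}$, as $\mathfrak p$ varies.

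**Lemma 3.4.** *For every $\mathfrak p$, the map $N\otimes_{R_*}\pi_*\hat R_{\mathfrak p}\to B_{\mathfrak p}$ is a projection. The pair $(L,U_A)$ is an object of $\mathcal E(X)$. If $A_{\mathfrak p}$ is perfect over $R_{\mathfrak p}$, then $U_A$ contains every point of $\operatorname{Spec}N$ above $\mathfrak p$.*

*Proof.* Write $\hat R=\hat R_{\mathfrak p}$, $\hat A=\hat A_{\mathfrak p}$, $B=B_{\mathfrak p}$ and $\hat N=N\otimes_{R_*}\hat R_*$. Let $\hat F$ be the fraction field of $\hat R_*$.

*(a) Every prime $\mathfrak r$ of $B$ contracts to a point of $U_A$.* Let $\mathfrak r$ lie over $\mathfrak q\subset\hat R_*$ and over $\mathfrak p'\subset R_*$. Let $D$ be the completion of the $\hat R$-algebra $\hat A$ at $\mathfrak q$. It is $\mathfrak p'$-local and $\mathfrak p'$-complete, so $A\to D$ factors through $\hat A_{\mathfrak p'}$.

The two maps $N\to\pi_*D$, through $B$ and through $B_{\mathfrak p'}$, agree after tensoring with $F$. They therefore agree, because $\pi_*D$ is torsion-free. Now $\mathfrak r$ is the contraction of a maximal ideal of $\pi_*D$. That ideal contracts in $B_{\mathfrak p'}$ to a prime above $\mathfrak p'$, which is maximal.

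*(b) The map $\hat N\to B$ is generically a projection.* By (S2), $\hat A\otimes_{A\otimes\hat R}\hat A$ is a factor of $\hat A\otimes_{\hat R}\hat A$, so it is complete. The map from $\hat A$ to it is a base change of the $K(\mathfrak p)$-equivalence $A\otimes\hat R\to\hat A$. It is therefore an equivalence.

It follows that $L\otimes_F\hat F\to B\otimes_{\hat R_*}\hat F$ is an epimorphism of finite étale $\hat F$-algebras. So it is the projection defined by some idempotent $e$.

*(c) Suppose $\mathfrak p$ has height at most one.* Then $N_{\mathfrak p}$ is regular, and so is $\hat N$. Hence $e\in\hat N$, and the finite birational map $e\hat N\to B$ is an isomorphism. By faithful flatness, $N$ is étale over $R_*$ at the points of $U_A$ above $\mathfrak p$.

*(d) Let $\mathfrak p$ be arbitrary.* A height one prime $\mathfrak q$ of $\hat R_*$ lies over a prime of height at most one. By (a) and (c), the finite map $\operatorname{Spec}B_{\mathfrak q}\to\operatorname{Spec}\hat N_{\mathfrak q}$ lands in the locus that is étale over $\hat R_*$. So this map is finite étale, and by (b) it is an open and closed immersion.

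Thus $e\in\hat N_{\mathfrak q}$ and $e\hat N_{\mathfrak q}=B_{\mathfrak q}$ for all such $\mathfrak q$. Both $\hat N$ and $B$ are reflexive $\hat R_*$-modules, so $e\in\hat N$ and $e\hat N=B$.

It follows that $U_A$ lies in the étale locus and that $N\to B$ is flat. Going down and (a) show that $U_A$ is closed under generization. It contains all generic points, because $B_\eta=L$. Finally, if $A_{\mathfrak p}$ is perfect, then $\hat A=A\otimes\hat R$ and so $e=1$. ∎

Thus $\hat N$ is the product of the completed local rings of $N$ above $\mathfrak p$, and $e$ is the indicator function of $U_A$ on this fibre.

**Proof of Theorem C.** The assignment $A\mapsto(L,U_A)$ is a contravariant functor. It is faithful by (S2) and Lemma 3.3.

To see that it is full, let $f:L\to L'$ define a morphism $(L',U_{A'})\to(L,U_A)$. By Lemma 3.3, there is a factor $C$ of $A\otimes A'$ whose generic fibre is the projection $(f,1):L\otimes_FL'\to L'$.

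Fix $\mathfrak p$, and let $e,e'$ be the idempotents of Lemma 3.4 for $A,A'$. On generic fibres, the map $\hat A'_{\mathfrak p}\to\hat C_{\mathfrak p}$ of finite étale $\hat R_{\mathfrak p}$-algebras is
$$e'(L'\otimes_F\hat F)\longrightarrow f(e)\,e'(L'\otimes_F\hat F).$$
Since $U_{A'}$ maps into $U_A$, we have $f(e)e'=e'$. So $\hat A'_{\mathfrak p}\simeq\hat C_{\mathfrak p}$ for all $\mathfrak p$, and $A'\simeq C$ by Lemma 3.1. The composite $A\to C\simeq A'$ induces $f$.

Finally, let $(L,U)\in\mathcal E(X)$. We have
$$\pi_*\big(K(\mathfrak p)\otimes\mathcal O(U)\big)=\prod_{y\in U,\ y\mapsto\mathfrak p}\kappa(y).$$
This holds for affine $U$ by flatness, for open $U$ by Mayer–Vietoris, and in general by passing to the colimit. So the map from $\mathcal O(U)$ to the product of its completed stalks at these points $y$ is the completion at $\mathfrak p$. The pair attached to $\mathcal O(U)$ is therefore naturally $(L,U)$. This proves the equivalence.

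If $A$ is dualizable, Lemma 3.4 gives $U_A=\operatorname{Spec}N$, so $\pi_*A=N$ is finite étale. The converse is clear. ∎

## 4. Elementary abelian groups

Write $R_\Gamma=C^*(B\Gamma;k)$. Undecorated tensor products are now over $k$. We use three known facts.

**(M1)** $\operatorname{StMod}(kG)$ is the smashing localization of $\mathcal K(G)$ consisting of the objects whose restriction to the trivial group vanishes. Its dualizable objects form $\operatorname{stmod}(kG)$ [BK]. Restriction to $H$ is base change along $k^{G/H}$ [Bal]. Restriction induces a symmetric monoidal equivalence
$$\mathcal K(G)\simeq\lim_{G/E\in\mathcal A(G)^{op}}\mathcal K(E),$$
and likewise for $\operatorname{StMod}$ [Ma2, §9; GP].

**(M2)** For a $p$-group $P$, every finite-dimensional module is an iterated extension of copies of $k$. So $\mathcal K(P)\simeq\operatorname{Mod}(R_P)$, with $k^{P/Q}$ corresponding to $R_Q$ [BK; Ma2, §9]. In particular, the $R_P$-module $R_Q$ is an iterated extension of $[P:Q]$ copies of $R_P$. For $E$ elementary abelian, decomposing products of orbits gives
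$$k\otimes_{R_E}k\simeq\prod_Ek,\qquad R_E\otimes_{R_E\otimes R_E}R_E\simeq C^*(LBE;k)\simeq\prod_ER_E,\tag{2}$$
where $LBE$ is the free loop space.

**(M3)** Let $T$ be a torus with $p$-torsion subgroup $H$. Then $\operatorname{Spec}\pi_*R_T=X_H$, and $R_H$ is finite free over $R_T$. The map $R_T\to R_H$ is a faithful Galois extension whose group is the torus $\bar T=T/H$. Module categories satisfy Galois descent along it and along its base changes [Ma1, §3]. The unit of $\operatorname{StMod}(kH)$ is $\mathcal O_{R_H}(X_H^\circ)$, where $X_H^\circ=X_H\setminus\{0\}$ [Ma2, §9].

### 4.1. Inertia

Let $E$ be elementary abelian and $A\in\operatorname{Sep}(R_E)$. For an $\mathbb E_\infty$-$k$-algebra $C$, put
$$\mathcal X_E(C)=\operatorname{Map}_k(R_E,C),\qquad\mathcal Y_A(C)=\operatorname{Map}_k(A,C).$$
By (2), the loop space of $\mathcal X_E(C)$ at any point is the discrete group $E(C)$ of locally constant functions $\operatorname{Spec}\pi_0C\to E$. The loop $g\in E$ is induced by translation along the loop $g$ in the topological group $BE$.

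By (S1), the fibres of $\mathcal Y_A(C)\to\mathcal X_E(C)$ are sets. So both spaces are $1$-types, and $\pi_1(\mathcal Y_A(C),y)\subset E(C)$ is the stabilizer of $y$ under monodromy. We say that $A$ *has inertia* $H\le E$ if this subgroup equals $H(C)$ for all $C$ and $y$.

**Lemma 4.1.**

1. *There is a unique decomposition $A=\prod_{H\le E}A_H$ in which $A_H$ has inertia $H$.*
2. *Every map from $A$ to an algebra of inertia $E$ factors through $A_E$.*
3. *If $A$ has inertia $D$, then $\operatorname{Res}_HA=A\otimes_{R_E}R_H$ has inertia $D\cap H$.*

*Proof.* Let $\sigma_g:A\to A$ be the result of applying the monodromy of $g\in E$ to $\mathrm{id}_A$. Put $\varepsilon_g=\varepsilon(\sigma_g,\mathrm{id}_A)$. By naturality, $g$ sends $y:A\to C$ to $y\sigma_g$. So $g$ fixes $y$ exactly when $y(\varepsilon_g)=1$.

Decompose $A$ according to the values of the finitely many idempotents $\varepsilon_g$. On each nonzero factor, the set $\{g:\varepsilon_g=1\}$ is a stabilizer, hence a subgroup. This proves (1) and (2). Part (3) follows from $\mathcal Y_{\operatorname{Res}_HA}=\mathcal Y_A\times_{\mathcal X_E}\mathcal X_H$. ∎

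### 4.2. Algebras with given inertia

Fix a splitting $E=H\times W$ and a torus $T$ with $p$-torsion subgroup $H$. Let $\mathcal S$ be the $\infty$-category of those $R_T\otimes R_W$-algebras that are separable over $R_T$.

**Proposition 4.2.** *The functor $A_0\mapsto A_0\otimes_{R_T}R_H$ is an equivalence from $\mathcal S$ to the category of separable $R_E$-algebras of inertia $H$.*

*Proof.* *The functor is well defined and fully faithful.* For an $R_T\otimes R_W$-algebra $A_0$, put $D=A_0\otimes_{R_T}A_0$. Then
$$A_0\otimes_{R_T\otimes R_W}A_0=D\otimes_{R_W\otimes R_W}R_W.\tag{3}$$
If $A_0\in\mathcal S$, this ring has the factor $A_0\otimes_{R_W\otimes R_W}R_W$, which is $\prod_WA_0$ by (2). The multiplication map is the projection to one of these copies. So $A_0$ is separable over $R_T\otimes R_W$.

By (M3) and (S1),
$$\operatorname{Sep}(R_T\otimes R_W)\simeq\operatorname{Sep}(R_E)^{h\bar T}.$$
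The group $\bar T$ is connected and $\operatorname{Sep}(R_E)$ is an ordinary category. So the right side is the full subcategory of those $A$ for which the induced homomorphism $\pi_1\bar T\to\operatorname{Aut}(A)$ is trivial. This proves full faithfulness.

*The image has inertia $H$.* Let $A=A_0\otimes_{R_T}R_H$, and define $\mathcal X_T$ and $\mathcal Y_{A_0}$ as in §4.1. Then $\mathcal Y_A=\mathcal Y_{A_0}\times_{\mathcal X_T}\mathcal X_H$, and $\mathcal Y_{A_0}\to\mathcal X_T$ has discrete fibres.

The map $\pi_1\mathcal X_H\to\pi_1\mathcal X_T$ is zero, because the translation loops become null in the simply connected group $BT$. So every loop in $\mathcal X_H$ lifts uniquely to a loop in $\mathcal Y_A$. The lift becomes trivial in $\mathcal Y_{A_0}$, and hence in $\mathcal X_W$. Thus $A$ has inertia $H$.

*Every algebra of inertia $H$ is in the image.* Let $A$ have inertia $H$. An element $\gamma\in\pi_1\bar T$ gives a loop of automorphisms of $R_E$, hence a loop in $\mathcal X_E(A)$. Up to inversion, the image of $\gamma$ in $\operatorname{Aut}(A)$ is the monodromy of this loop applied to $\mathrm{id}_A$.

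Since $\bar T$ acts by $R_W$-algebra maps, the loop is trivial in $\mathcal X_W(A)$. So it lies in $H(A)$ and fixes $\mathrm{id}_A$. Therefore $A=A_0\otimes_{R_T}R_H$ with $A_0$ separable over $R_T\otimes R_W$.

It remains to show that $A_0$ is separable over $R_T$. We check the two hypotheses of (S3) for $D\to A_0$.

First, $A_0$ is a retract of (3), and $R_W$ is perfect over $R_W\otimes R_W$ by (M2). So $A_0$ is perfect over $D$.

Second, the equivalence $A_0\otimes_DA_0\simeq A_0$ can be checked after the faithful base change $R_T\to R_H$. There it says that $\mathcal Y_A\to\mathcal Y_A\times_{\mathcal X_H}\mathcal Y_A$ is a monomorphism, where $\mathcal Y_A\to\mathcal X_H$ comes from the projection $E\to H$. Equivalently, $\mathcal Y_A(C)\to\mathcal X_H(C)$ has discrete fibres for every $C$. This holds because it is a map of $1$-types that induces the identity of $H(C)$ on fundamental groups. ∎

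The group $W$ acts on the $R_W$-algebra $k$. So $\tilde A=A_0\otimes_{R_W}k$ is an $R_T$-algebra with a $W$-action.

**Proposition 4.3.** *The functor $A_0\mapsto\tilde A$ is an equivalence from $\mathcal S$ to the category of $W$-equivariant algebras $\mathcal O(U)$, where $U\in\mathcal E(X_H)$ carries a free $W$-action.*

*Proof.* By (2), $\tilde A\otimes_{A_0}\tilde A\simeq\prod_W\tilde A$ via the maps $(1,g)$. So $\tilde A$ is separable, and $\varepsilon(1,g)=0$ for $g\ne1$. By Theorem C, it has the stated form.

We claim that $\tilde A\otimes_{A_0}-$ is conservative. By (M2), $\tilde A$ is an iterated extension of $|W|$ copies of $A_0$. So this functor commutes with completion at any $\mathfrak p\in X_H$. By Lemma 3.2, the completion of $\tilde A$ is even and finite étale over that of $A_0$. Computing Euler characteristics at the generic points shows that its rank is $|W|$, so it is faithfully flat. The claim now follows from Lemma 3.1.

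The functor $-\otimes_{R_W}k$, from all $R_T\otimes R_W$-algebras to $R_T$-algebras with $W$-action, has right adjoint $B\mapsto B^{hW}$. The natural map
$$B^{hW}\otimes_{R_W}M^{hW}\to(B\otimes M)^{hW}$$
is an equivalence for $M=k$, hence for $M=k^W$. So the counit is an equivalence. The unit $A_0\to\tilde A^{hW}$ therefore becomes an equivalence after applying $-\otimes_{R_W}k=-\otimes_{A_0}\tilde A$. By the claim,
$$A_0\simeq\tilde A^{hW}\qquad(A_0\in\mathcal S).\tag{4}$$
This proves full faithfulness.

Now let $W$ act freely on $U\subset\operatorname{Spec}N$, written in normal form. Fixed loci are open and closed, so $W$ acts freely on the whole étale locus. The $W$-stable open neighbourhoods $V$ of $U$ in that locus are cofinal.

Each such $V$ is a finite étale $W$-torsor over an open subset $V/W\subset\operatorname{Spec}N^W$, which is étale over $X_H$. Computing on affine opens gives $\mathcal O(V)^{hW}=\mathcal O(V/W)$. Hence
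$$A_0=\operatorname*{colim}_V\mathcal O(V)^{hW}=\mathcal O(U/W)$$
belongs to $\mathcal S$. The counit gives $A_0\otimes_{R_W}k=\operatorname{colim}_V\mathcal O(V)=\mathcal O(U)$. ∎

## 5. Proof of Theorem B

By Theorem C and the case $W=1$ of Proposition 4.2, the functor $\mathcal O_{R_E}$ is an anti-equivalence from $\mathcal E(X_E)$ to the separable $R_E$-algebras of inertia $E$. Its construction in §2.2 does not involve a torus, and it is compatible with all maps in $\mathcal A(G)$.

For $A\in\operatorname{Sep}(\mathcal K(G))$, define $\mathcal F_A(E)$ by
$$\mathcal O_{R_E}(\mathcal F_A(E))=(\operatorname{Res}_EA)_E.$$
Given $G/H\to G/E$, the base change of this algebra to $R_H$ is a factor of $\operatorname{Res}_HA$ of inertia $H$. So it is a factor of $(\operatorname{Res}_HA)_H$. This defines the structure maps of $\mathcal F_A$. The construction is functorial in $A$ by Lemma 4.1(2), and it takes products to disjoint unions.

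The slice of $\mathcal A(G)$ over $G/E$ is $\mathcal A(E)$. So a fixed-point system for $G$ is the same as a compatible family of fixed-point systems for the groups $E$. By (M1) and (S1), separable algebras have the same descent property, and $A\mapsto\mathcal F_A$ commutes with restriction. We may therefore assume that $G=E$.

Let $D\le E$, and let $U\in\mathcal E(X_D)$ carry a free $E/D$-action. Define
$$\langle U\rangle(H)=\begin{cases}U\times_{X_D}X_H&\text{if }H\le D,\\ \varnothing&\text{otherwise.}\end{cases}$$
This satisfies (1), because elements of $D$ act trivially and the other elements have no fixed points. For every fixed-point system $\mathcal F$,
$$\operatorname{Hom}(\langle U\rangle,\mathcal F)=\operatorname{Hom}_{X_D}(U,\mathcal F(D))^{E/D}.\tag{5}$$

Every fixed-point system is a disjoint union of such systems. Indeed, let $U_D\subset\mathcal F(D)$ be the open and closed locus on which $E/D$ acts freely. Decompose $\mathcal F(H)$ according to the subgroup $D\ge H$ of elements that act as the identity on a given component. By (1), the piece indexed by $D$ is $U_D\times_{X_D}X_H$. So $\mathcal F=\coprod_D\langle U_D\rangle$.

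If $B$ has inertia $D$, Lemma 4.1(3) gives $\mathcal F_B=\langle\mathcal F_B(D)\rangle$. Here $\mathcal F_B(D)$ is the free $E/D$-object attached to $B$ by Propositions 4.2 and 4.3, and every free object occurs in this way. With Lemma 4.1(1), this shows that each $\mathcal F_A$ satisfies (1) and that $A\mapsto\mathcal F_A$ is essentially surjective.

For full faithfulness, it suffices to consider maps $A\to B$ where $B$ has inertia $D$. Tensoring (4) with the finite free $R_T$-module $R_D$ gives $B\simeq(B\otimes_{R_E}R_D)^{h(E/D)}$. By Lemma 4.1(2),
$$\operatorname{Hom}(A,B)=\operatorname{Hom}_{R_D}(\operatorname{Res}_DA,\operatorname{Res}_DB)^{E/D}=\operatorname{Hom}_{X_D}(\mathcal F_B(D),\mathcal F_A(D))^{E/D}.$$
By (5), this is $\operatorname{Hom}(\mathcal F_B,\mathcal F_A)$.

Finally, $A$ lies in $\operatorname{StMod}(kG)$ if and only if $\operatorname{Res}_1A=0$, that is, if and only if $\mathcal F_A(1)=\varnothing$. ∎

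The algebra $k^{E/D}=R_D$ has inertia $D$. So $k^Z$ corresponds to the system $E\mapsto Z^E\times X_E$. By (M3), its image in $\operatorname{StMod}(kG)$ corresponds to $E\mapsto Z^E\times X_E^\circ$.

## 6. Proof of Theorem A

Now let $k$ be separably closed.

### 6.1. The classification

Let $A$ be a separable algebra in $\operatorname{stmod}(kG)$. Let $E$ have rank $r\geq1$, and let $T$ be a torus with $p$-torsion subgroup $E$. By (1), $U=\mathcal F_A(E)$ lies over $X_E^\circ$.

For $\mathfrak p\in X_E^\circ$, the algebra $\mathcal O(U)_{\mathfrak p}\otimes_{R_T}R_E$ is a factor of $(\operatorname{Res}_EA)_{\mathfrak p}$. So it is perfect over $(R_E)_{\mathfrak p}$, and its retract $\mathcal O(U)_{\mathfrak p}$ is perfect over $(R_T)_{\mathfrak p}$. By Lemma 3.4, $U\to X_E^\circ$ is finite étale.

The space $X_E^\circ$ with the degree zero part of its structure sheaf is $\mathbb P^{r-1}_k$, and the full structure sheaf locally has a unit of degree $2$. Étale algebras are even, so the finite étale covers of $X_E^\circ$ are those of $\mathbb P_k^{r-1}$. Projective space over a separably closed field is simply connected. So $U$ is the product of $X_E^\circ$ with a finite set, and $\mathcal F_A$ is a presheaf as in Theorem A.

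Conversely, such a presheaf defines a separable algebra $A$ in $\operatorname{StMod}(kG)$ by Theorem B. The restriction of the system to $E$ is $\coprod_{D\ne1}\langle Z_D\times X_D^\circ\rangle$, where each $Z_D$ is a finite free $E/D$-set. Hence $\operatorname{Res}_EA\cong k^{\coprod Z_D}$ is dualizable. By (M1), $A$ is dualizable. This proves the anti-equivalence.

### 6.2. Parts (1) and (2)

The following argument is modelled on the theory of subpairs of Alperin and Broué [AB].

Let $\mathcal F$ be a presheaf as in Theorem A. For a $p$-subgroup $Q\neq1$, define $\mathcal F(Q)$ as the set of families $(x_E\in\mathcal F(E))_{1\ne E\le Q}$ that are compatible with restriction and with conjugation by $Q$. This extends $\mathcal F$ to all nontrivial $p$-subgroups. We claim that
$$\mathcal F(Q)\xrightarrow{\ \cong\ }\mathcal F(P)^{Q/P}\qquad\text{for }1\neq P\trianglelefteq Q.\tag{6}$$

First let $C\le Q$ be central of order $p$. An element of $\mathcal F(C)^Q$ extends uniquely to each elementary abelian group $EC$. Restricting these extensions to $E$ gives the unique family that extends it. So $\mathcal F(Q)=\mathcal F(C)^Q$. In general, choose $C\le P\cap Z(Q)$. Then $\mathcal F(Q)=(\mathcal F(C)^P)^{Q}=\mathcal F(P)^Q$, which proves (6).

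A *pair* is $(Q,x)$ with $Q\ne1$ a $p$-subgroup and $x\in\mathcal F(Q)$. Write $(Q,x)\le(S,y)$ if $Q\le S$ and $y|_Q=x$. The group $G$ acts on the poset of pairs.

**Lemma 6.1.** *Any two maximal pairs above a given pair are conjugate. They are equal if $G$ has a normal Sylow $p$-subgroup.*

*Proof.* We use downward induction on the order of $Q$ for the given pair $(Q,x)$, which we may assume is not maximal. Let $\Gamma$ be the stabilizer of $x$ in $N_G(Q)$, and let $Q^+$ be a Sylow $p$-subgroup of $\Gamma$. By (6), $x$ extends uniquely to $x^+\in\mathcal F(Q^+)$. Fix a maximal pair $m\ge(Q^+,x^+)$.

Let $(S,y)$ be any maximal pair above $(Q,x)$. Then $Q<N_S(Q)\le\Gamma$. After conjugating $(S,y)$ by an element of $\Gamma$, we have $N_S(Q)\le Q^+$. No conjugation is needed if $G$ has a normal Sylow $p$-subgroup, since then $\Gamma$ has one too.

By (6), $y$ and $x^+$ have the same restriction to $N_S(Q)$. So $(S,y)$ and $m$ lie above a common pair whose group is larger than $Q$, and the induction hypothesis applies. ∎

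*Proof of (1).* Let $Z$ be the $G$-set of maximal pairs. By (6) and maximality, $S$ is a normal Sylow $p$-subgroup of the stabilizer of $(S,y)$. So a $p$-subgroup $Q$ fixes $(S,y)$ exactly when $Q\le S$. By Lemma 6.1, the natural map
$$Z^Q\to\mathcal F(Q),\qquad(S,y)\mapsto y|_Q$$
is bijective for all $Q\ne1$. So the algebra corresponding to $\mathcal F$ is $k^Z$. Note that $Z$ has no free orbits.

Now let $G$ be a $p$-group, and let $Z,Z'$ be $G$-sets without free orbits. A map of the associated presheaves extends to maps $\varphi_Q:Z^Q\to Z'^Q$ for all $Q\ne1$. It is induced by a unique $G$-map, namely $z\mapsto\varphi_{G_z}(z)$. ∎

*Proof of (2).* By Lemma 6.1, $\mathcal F$ is a disjoint union indexed by the conjugacy classes of maximal pairs. If the algebra is indecomposable, there is a single class. Every element of $\mathcal F(E)$ is then a restriction of a conjugate of one fixed pair, so $|\mathcal F(E)|\le|G|$. There are finitely many such presheaves up to isomorphism. ∎

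### 6.3. Part (3)

The example is modelled on the classical failure of the signalizer functor theorem in rank two.

Choose a prime power $q\equiv1\pmod p$. Let $V\subset GL_3(\mathbb F_q)$ be the upper unitriangular group, with root subgroups $V_{12},V_{23},V_{13}$. Put
$$E=\{\operatorname{diag}(s,1,t^{-1}):s^p=t^p=1\},\qquad G=V\rtimes E .$$
The group $E$ acts on the three root subgroups through the characters $s$, $t$ and $st$. Let $C_{12},C_{23},C_{13}$ be their kernels. Then $C_V(C_{ij})=V_{ij}$.

Every $p$-subgroup of $G$ is conjugate to a unique subgroup of $E$, and $N_G(E)=E$. For $C\le E$ of order $p$, we have $N_G(C)=C_V(C)E$ and $(G/E)^C=N_G(C)/E$. So a presheaf as in Theorem A amounts to:

* a finite set $\mathcal F(E)$;
* for each $C\le E$ of order $p$, a finite $N_G(C)/C$-set $\mathcal F(C)$ with a bijection $\mathcal F(C)^E\cong\mathcal F(E)$.

Take $\mathcal F(C_{13})=V_{13}E/E$, which has exactly one $E$-fixed point. Let $\mathcal F(E)$ and all the other $\mathcal F(C)$ be single points.

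Suppose that the corresponding algebra is $k^Z$, and let $z$ be the unique point of $Z^E$. Then $Z^{C_{12}}=Z^{C_{23}}=\{z\}$, so $z$ is fixed by $V_{12}$ and $V_{23}$. It is therefore fixed by $[V_{12},V_{23}]=V_{13}$. But $z\in Z^{C_{13}}\cong V_{13}E/E$, on which $V_{13}$ acts freely. This is a contradiction.

For $p=2$ and $q=3$, the group $G$ has order $108$. ∎
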